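# Optimal Self-Play Regret via Reference Tracking

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the regret that learning players must incur when they repeatedly play a general-sum concave game. We give uncoupled dynamics whose individual regret is bounded independently of the horizon in every concave game with Lipschitz gradients. The best previous bounds grew logarithmically with the horizon. In Euclidean geometry our bound is dimension-free, and we prove a matching lower bound: with $n$ players, $T$ rounds and unit parameters, the minimax regret is $\Theta(\min\{\sqrt T,\sqrt n\})$.

For finite games with $d$ actions per player, we show that the recent $O(\sqrt n\log d)$ upper bound is optimal up to a factor $\sqrt{\log(n\log d)}$. Both lower bounds hold for centralized, randomized algorithms with exact feedback. The upper bound adapts the reference-tracking architecture of Lu and Zhu from distributed control.

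## 1. Problem and results

### 1.1 Model

Player $i\in[n]$ has a compact convex strategy set $X_i$ in a finite-dimensional normed space. Let $D>0$ be the largest diameter of these sets. The utility $u_i$ is concave and differentiable in $x_i$, and $g_i=\nabla_{x_i}u_i$ satisfies

$$
\|g_i(x)\|_*\le G,\qquad
\|g_i(x)-g_i(x')\|_*\le L\Big(\sum_j\|x_j-x_j'\|^2\Big)^{1/2}, \tag{1}
$$

where $L>0$. No monotonicity or higher-order smoothness is assumed.

In round $t$ the players simultaneously choose $x^t$, and player $i$ observes $g_i(x^t)$. Its regret is

$$
\mathrm{Reg}_i(T)=\max_{x_i^*\in X_i}\sum_{t=1}^T\big[u_i(x_i^*,x^t_{-i})-u_i(x^t)\big].
$$

The empirical distribution of play is a coarse correlated equilibrium (CCE) up to error $\max_i\mathrm{Reg}_i(T)/T$.

Dynamics are *uncoupled* if each player uses only its own observations and the public parameters. A *centralized algorithm* chooses all strategies using all past observations, and may be randomized.

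In a *finite game*, each player has $d$ actions and payoffs lie in $[0,1]$. Players choose mixed strategies and observe the exact expected payoff of each of their actions.

### 1.2 Best previous results

**Concave games.** Syrgkanis et al. [2] obtained individual regret $O(T^{1/4})$. Farina et al. [3] obtained $O(nd\,\|X\|_1^2\log T)$ for convex sets in $\mathbb R^d$, where $\|X\|_1$ bounds the $\ell_1$ norm of a strategy. Cautious Optimism [4] gives $O(\log T)$ for further regularizers. Constant regret was known under additional structure, such as variational stability [5].

**Finite games.** Following the polylogarithmic bound of Daskalakis, Fishelson and Golowich [6], constant regret was obtained in 2026 by Liu, Farina and Ozdaglar [7] and by Abbadi, Laraki and Mertikopoulos [8]. The best bound is $O(\sqrt n\log d)$, due to Soleymani and Piliouras [9]. Ha and Luo [10] match it and leave its optimality open. These results cover multilinear games on simplices and, by kernelization, on $0/1$ polytopes. They do not cover general concave games.

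**Lower bounds.** Tsuchiya [11] proved $\Omega(\min\{T,\log d\})$ for deterministic dynamics in two-player games. I know of no earlier algorithm-independent regret lower bound in these models that grows with $n$.

Two questions therefore remained. Is constant regret possible in all smooth concave games? Must regret grow with the number of players?

### 1.3 New results

**Theorem 1 (constant regret).** There are deterministic uncoupled dynamics with the following guarantees, for every game satisfying (1), every player $i$ and every $T$.

(a) If the norms are Euclidean, then
$$\mathrm{Reg}_i(T)\le GD+9\sqrt n\,LD^2 .$$
Each player computes two projections per round.

(b) For arbitrary norms, suppose each $X_i$ carries a continuous 1-strongly convex function with values in $[0,\Omega]$. Then
$$\mathrm{Reg}_i(T)\le GD+502\sqrt n\,L\,\Omega .$$

In particular, empirical play approaches the set of CCEs at rate $O(1/T)$.

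For comparison, [3] assumes $\|g_i(x)-g_i(x')\|_\infty\le L_0\sum_j\|x_j-x'_j\|_1$, which gives (1) with $L=\sqrt nL_0$. For $d\geq3$, a multiple of $\|x\|_p^2$ with $p=1+1/\ln d$ has $\Omega=O(\|X\|_1^2\log d)$. So (b) improves $O(nd\|X\|_1^2\log T)$ to $O(n\|X\|_1^2\log d)$, with the gradient and smoothness parameters suppressed as in [3].

**Theorem 2 (matching lower bound).** Let $n\ge144T$. There is a distribution over games on Euclidean unit balls, satisfying (1) with $G=L=1$, on which every centralized algorithm has
$$\mathbb E\,\frac1n\sum_i\mathrm{Reg}_i(T)\ge\frac{\sqrt T}{4}.$$

For a class of games, define the minimax regret guaranteed at all times up to $T$ by
$$
\mathcal R(T)=\inf_{\text{algorithm}}\ \sup_{\text{game}}\ \sup_{t\le T}\ \mathbb E\max_i\mathrm{Reg}_i(t).
$$

**Corollary 3.** For Euclidean games of unrestricted dimension with $G=L=1$ and $D=2$,
$$\mathcal R(T)=\Theta\big(\min\{\sqrt T,\sqrt n\}\big).$$
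For any parameters with $G\ge LD$, we have $\mathcal R(\infty)=\Theta(GD+\sqrt nLD^2)$. Both statements hold for deterministic uncoupled dynamics and for centralized randomized algorithms.

**Theorem 4 (finite games).** Let $C_0=2\cdot10^5$ and $n\ge2$. Suppose the integers $b,T$ satisfy
$$1\le b\le\log_2d,\qquad b\le T\le\frac{nb}{C_0\ln(nb)}.$$
There is a distribution over $n$-player, $d$-action games on which every centralized algorithm has
$$\mathbb E\,\frac1n\sum_i\mathrm{Reg}_i(T)\ge\frac{\sqrt{bT}}{20}.$$

Take $b=\lfloor\log_2d\rfloor$. In the stated range of $T$, the adversarial rate $O(\sqrt{T\log d})$ of Hedge is then optimal even in self-play. Taking $T$ maximal and using [9] gives, whenever $n\ge C_0\ln(nb)$,

$$
\frac{c\,\sqrt n\,\log d}{\sqrt{\log(n\log_2 d)}}\ \le\ \mathcal R(\infty)\ \le\ C\sqrt n\log d \tag{2}
$$

with absolute constants $c,C>0$. This determines the exponent of $n$. I do not close the remaining factor in (2).

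### 1.4 The idea and its sources

Lu and Zhu [1, Algorithm 1] steer a coupled physical network to an equilibrium using two layers. Auxiliary variables follow a rule whose convergence is proved on its own. Each agent tracks its auxiliary variable by local feedback, with a gain large enough to dominate the coupling. An input-to-state stability estimate then transfers convergence to the physical states.

We give each learner the same two layers. Its auxiliary *reference point* has square-summable steps **against every gradient sequence**. Its played strategy is held near the reference with stiffness $2\sqrt nL$, which dominates the coupling in (1). Input-to-state stability then makes the steps of the played strategies square-summable too. This avoids summing the players' regrets, where negative regrets have been the main obstacle.

We also use optimistic prediction [2], separate step sizes for prediction and update [12], and the principle of slowing down a successful player [3, 4, 10]. The lower bounds use a chain of hidden random directions in the tradition of Nemirovski [13].

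## 2. The cascade lemma

Fix $\eta=1/(2\sqrt nL)$. For a single player we drop the index $i$, write $x_t,g_t$ for its strategy and gradient in round $t$, and put
$$v_t=\eta g_t,\qquad\Delta_t=v_t-v_{t-1}\quad(t\ge2).$$
The first strategy $x_1$ is arbitrary.

Call a learning rule an *$(A,\kappa,V)$-tracker* if, for every gradient sequence, every $T$ and every $x^*\in X$,

$$
\sum_{t=2}^T\langle v_t,x^*-x_t\rangle\le A+\kappa\sum_{t=2}^T\|\Delta_t\|_*^2, \tag{R}
$$

and there are numbers $m_t\ge0$ such that

$$
\|x_{t+1}-x_t\|\le\|\Delta_t\|_*+m_t\quad(t\ge2),\qquad\sum_{t\ge2}m_t^2\le V. \tag{M}
$$

**Lemma 5.** If all players use $(A,\kappa,V)$-trackers, then every player satisfies $\sum_{t\ge2}\|\Delta_t\|_*^2\le D^2+V$ and
$$\mathrm{Reg}_i(T)\le GD+2\sqrt nL\,\big(A+\kappa(D^2+V)\big).$$

*Proof.* Put $\rho_t=(\sum_i\|x_i^t-x_i^{t-1}\|^2)^{1/2}$ and $\mu_t=(\sum_im_{i,t}^2)^{1/2}$. By (1),
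$$\|\Delta_{i,t}\|_*\le\frac{\rho_t}{2\sqrt n}.$$
Hence (M) and Minkowski's inequality give the input-to-state estimate
$$\rho_{t+1}\le\tfrac12\rho_t+\mu_t,\qquad\rho_2\le\sqrt nD.$$

Thus the vector $\rho=(\rho_2,\dots,\rho_T)$ is coordinatewise at most
$$\tfrac12(0,\rho_2,\dots,\rho_{T-1})+(\sqrt nD,\mu_2,\dots,\mu_{T-1}).$$
Taking Euclidean norms gives $\|\rho\|_2\le2\sqrt{n(D^2+V)}$, which proves the first claim.

By concavity, regret is at most linearized regret. Round 1 contributes at most $GD$. The other rounds are bounded by (R), divided by $\eta$. ∎

## 3. A Euclidean tracker: proof of Theorem 1(a)

Choose any $y_2\in X$ and set $w_1=1$. In round $t\ge2$, play
$$x_t=\mathrm{proj}_X(y_t+v_{t-1}).$$
After observing $v_t$, update the reference point $y_t$ as follows:

$$
z_t=\mathrm{proj}_X(y_t+v_t),\qquad \delta_t=z_t-y_t,
$$
$$
\frac1{w_t}=\frac1{w_{t-1}}+\frac{\|\delta_t\|^2}{4D^2},\qquad
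y_{t+1}=y_t+w_t\delta_t .
$$

Since $0<w_t\le1$, the reference stays in $X$.

**Property (M).** Projection is nonexpansive, so we may take $m_t=w_t\|\delta_t\|$. Moreover,
$$m_t^2\le w_tw_{t-1}\|\delta_t\|^2=4D^2(w_{t-1}-w_t).$$
This telescopes, giving $V=4D^2$.

**Property (R).** Put $e_t=z_t-x_t$. The optimality conditions of the two projections give

$$
\langle v_t,x^*-z_t\rangle\le\langle\delta_t,x^*-y_t\rangle-\|\delta_t\|^2,
\qquad
\langle v_{t-1},e_t\rangle\le\langle\delta_t-e_t,e_t\rangle .
$$

The second inequality implies

$$
\langle v_t,e_t\rangle\le\langle\delta_t+\Delta_t,e_t\rangle-\|e_t\|^2
\le\tfrac14\|\delta_t+\Delta_t\|^2
\le\tfrac38\|\delta_t\|^2+\tfrac34\|\Delta_t\|^2 .
$$

The reference update gives the identity

$$
\langle\delta_t,x^*-y_t\rangle=\frac{\|y_t-x^*\|^2-\|y_{t+1}-x^*\|^2}{2w_t}+\frac{w_t}2\|\delta_t\|^2 .
$$

Combining these and using $w_t\le1$,

$$
\langle v_t,x^*-x_t\rangle\le\frac{\|y_t-x^*\|^2-\|y_{t+1}-x^*\|^2}{2w_t}-\tfrac18\|\delta_t\|^2+\tfrac34\|\Delta_t\|^2 .
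$$

Since $1/w_t$ is nondecreasing, summation by parts bounds the sum of the fractions by
$$\frac{D^2}{2w_T}=\frac{D^2}2+\frac18\sum_{t=2}^T\|\delta_t\|^2 .$$
The $\delta_t$ terms cancel, so (R) holds with $A=D^2/2$ and $\kappa=3/4$. Lemma 5 gives regret at most $GD+8.5\sqrt nLD^2$. ∎

## 4. A tracker for any norm: proof of Theorem 1(b)

Projections in other norms need not be nonexpansive. We instead keep the reference in the dual space, and average the mirror map along the two directions in which the reference moves.

### 4.1 The rule

Let $\psi:X\to[0,\Omega]$ be 1-strongly convex, normalized so that $\min\psi=0$. Every point of $X$ is within $\sqrt{2\Omega}$ of the minimizer. This holds for each player, so $D^2\le8\Omega$.

The conjugate $\psi^*(\theta)=\max_{x\in X}\{\langle\theta,x\rangle-\psi(x)\}$ has a 1-Lipschitz gradient with values in $X$. Define

$$
H(\theta)=2\int_0^1\psi^*(a\theta)\,da,\qquad
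Q(\theta)=\nabla H(\theta)=\int_0^12a\,\nabla\psi^*(a\theta)\,da,
$$
$$
J(\theta,v)=\int_0^\infty e^{-s}Q(\theta+sv)\,ds .
$$

The maps $Q$ and $J$ take values in $X$, and $Q$ is $\frac23$-Lipschitz. The function $H$ is convex and satisfies

$$H(0)=0,\qquad H(\theta)\ge\langle\theta,x^*\rangle-2\Omega\quad(x^*\in X). \tag{3}$$

Start with $\theta_2=0$ and $w_2=1/4$. In round $t\ge2$, play
$$x_t=J(\theta_t,v_{t-1}).$$
Put $y_t=Q(\theta_t)$ and $B_t(v)=H(\theta_t+v)-H(\theta_t)-\langle v,y_t\rangle$. Update by

$$
\gamma_t=\langle v_{t-1},x_t-y_t\rangle-2B_t(v_{t-1}/2),\qquad a_t=\min\{4\gamma_t,D^2\},
$$
$$
\frac1{w_{t+1}}=\frac1{w_t}+\frac{a_t}{16\Omega},\qquad
\theta_{t+1}=\frac{w_{t+1}}{w_t}(\theta_t+w_tv_t).
$$

Thus $\theta_{t+1}=w_{t+1}\sum_{s=2}^tv_s$. The rule assumes exact evaluation of the integrals above.

### 4.2 Two estimates

**Lemma 6.** For $0<c\le1$, we have $\|J(c\theta,v)-J(\theta,v)\|\le3(1-c)D$.

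*Proof.* Two averages of the same $X$-valued function differ by at most $D$ times the total variation distance between the averaging measures.

The points $Q(\theta)$ and $Q(c\theta)$ average $a\mapsto\nabla\psi^*(a\theta)$ with densities $2a$ on $[0,1]$ and $2a/c^2$ on $[0,c]$. These are at distance $1-c^2$. Hence $\|J(c\theta,cv)-J(\theta,v)\|\le2(1-c)D$.

The points $J(c\theta,v)$ and $J(c\theta,cv)$ average $s\mapsto Q(c\theta+sv)$ with densities $e^{-s}$ and $e^{-s/c}/c$. Both densities dominate $e^{-s/c}$, so their distance is at most $1-c$. ∎

**Lemma 7.** We have $\gamma_t\ge0$ and $\|x_t-y_t\|^2\le a_t$. Also, $\|Q(\theta_t+rv_{t-1})-y_t\|^2\le a_t$ for $0\le r\le1/2$.

*Proof.* Write $B=B_t$, $p=v_{t-1}$ and $f(s)=B(sp)$. Then $B(0)=0$ and $\nabla B(0)=0$. Let $S$ be exponentially distributed with mean 1. Integration by parts gives
$$\langle p,x_t-y_t\rangle=\mathbb Ef'(S)=\mathbb Ef(S),$$
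so $\gamma_t=\mathbb Ef(S)-2f(1/2)$.

We use the standard inequality for a convex function with 1-Lipschitz gradient:

$$B(\alpha)\ge B(\beta)+\langle\alpha-\beta,\nabla B(\beta)\rangle+\tfrac12\|\nabla B(\alpha)-\nabla B(\beta)\|^2. \tag{4}$$

Apply (4) with $\beta=p/2$, once with $\alpha=0$ and once with $\alpha=Sp$. Add the two inequalities and take expectations. The linear terms cancel, leaving

$$
\gamma_t\ge\tfrac12\|\nabla B(p/2)\|^2+\tfrac12\mathbb E\|\nabla B(Sp)-\nabla B(p/2)\|^2
\ge\tfrac14\mathbb E\|\nabla B(Sp)\|^2\ge\tfrac14\|x_t-y_t\|^2 .
$$

Next apply (4) with $\alpha=0$ and $\beta=rp$. Since $f$ is convex, $rf'(r)-f(r)$ is nondecreasing for $r\ge0$. Therefore

$$
\tfrac12\|\nabla B(rp)\|^2\le rf'(r)-f(r)\le\tfrac12f'(\tfrac12)-f(\tfrac12)\le f(1)-2f(\tfrac12)\le\gamma_t,
$$

where the last step is Jensen's inequality. Both distances in the statement are also at most $D$. ∎

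### 4.3 Property (R)

Put $F_t=H(\theta_t)/w_t$. Since $H$ is convex, $H(0)=0$ and $w_{t+1}\le w_t$,
$$F_{t+1}\le\frac{H(\theta_t+w_tv_t)}{w_t}=F_t+\langle v_t,y_t\rangle+\frac{B_t(w_tv_t)}{w_t}.$$

Convexity, $w_t\le1/4$ and $B_t(v)\le\frac12\|v\|_*^2$ give

$$
\frac{B_t(w_tv_t)}{w_t}\le4B_t(v_t/4)\le2B_t(v_{t-1}/2)+2B_t(\Delta_t/2)\le2B_t(v_{t-1}/2)+\tfrac14\|\Delta_t\|_*^2 .
$$

By Lemma 7 and $\gamma_t\ge a_t/4$,

$$
F_{t+1}-F_t-\langle v_t,x_t\rangle\le-\gamma_t+\sqrt{a_t}\,\|\Delta_t\|_*+\tfrac14\|\Delta_t\|_*^2\le-\tfrac18a_t+\tfrac94\|\Delta_t\|_*^2 .
$$

We have $F_2=0$, and (3) gives
$$F_{T+1}\ge\sum_{t=2}^T\langle v_t,x^*\rangle-8\Omega-\frac18\sum_{t=2}^Ta_t .$$
Summing proves (R) with $A=8\Omega$ and $\kappa=9/4$.

### 4.4 Property (M)

Write $\theta=\theta_t$, $w=w_t$, $p=v_{t-1}$ and $c=w_{t+1}/w_t$. Then $1-c=w_{t+1}a_t/(16\Omega)$. Since $a_t\le D^2\le8\Omega$, we also have $w\le\frac98w_{t+1}$. We pass from $x_{t+1}$ to $x_t$ in three steps.

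1. By Lemma 6,
$$\|x_{t+1}-J(\theta+wv_t,v_t)\|\le3(1-c)D\le\tfrac32w_{t+1}\sqrt{a_t}.$$

2. By the Lipschitz bound on $Q$,
$$\|J(\theta+wv_t,v_t)-J(\theta+wp,p)\|\le\tfrac23(1+w)\|\Delta_t\|_*\le\|\Delta_t\|_* .$$

3. Splitting the integral defining $x_t$ at $s=w$ gives
$$J(\theta+wp,p)-x_t=e^w\int_0^we^{-s}\big(x_t-Q(\theta+sp)\big)\,ds .$$
By Lemma 7, its norm is at most $2(e^w-1)\sqrt{a_t}\le\frac83w\sqrt{a_t}\le3w_{t+1}\sqrt{a_t}$.

We may therefore take $m_t=5w_{t+1}\sqrt{a_t}$. Since $w_{t+1}^2a_t\le16\Omega(w_t-w_{t+1})$, property (M) holds with $V=100\Omega$. Lemma 5 and $D^2\le8\Omega$ now give regret at most $GD+502\sqrt nL\Omega$. ∎

**Adversarial opponents.** Either tracker can be protected by the usual monitoring device. If $\sum_t\|\Delta_t\|_*^2$ ever exceeds $D^2+V$, switch to a standard no-regret algorithm. By Lemma 5 this never happens in self-play. Against arbitrary gradients of norm at most $G$, property (R) covers the rounds before the violation. The regret bound therefore increases by at most $GD$ plus the standard $O(\sqrt T)$ term.

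## 5. The lower bound for concave games

Both lower bounds reward the players for moving along a hidden direction. Once they collectively do so, the reward moves to a new hidden direction. Local notation from Sections 2–4 is no longer in force.

### 5.1 A stopping rule

Let $\pi:\mathbb R\to[0,1]$ be continuous and piecewise $C^1$. For $y\in\mathbb R^K$, put $P_0=1$ and
$$P_k(y)=\prod_{j\le k}(1-\pi(y_j)),\qquad h_k(y)=\pi(y_k)P_{k-1}(y).$$
Then $h_k\ge0$ and $\sum_kh_k=1-P_K$. If $\pi(y_k)=1$, then $P_K=0$ and $h_l=0$ for all $l>k$.

**Lemma 8.**

(a) If $|\pi'|\le\frac12\sqrt\pi$, then $\|h(y)-h(y')\|_1\le\|y-y'\|_2$.

(b) If $|\pi'|\le\lambda\pi$, then $\|h(y)-h(y')\|_1\le2\lambda\|y-y'\|_\infty$.

*Proof.* We have $\partial_jh_k=0$ for $k<j$, and $|\partial_jh_j|=|\pi'(y_j)|P_{j-1}$. For $k>j$, the quantity $|\partial_jh_k|$ equals $|\pi'(y_j)|P_{j-1}$ times $\pi(y_k)\prod_{j<l<k}(1-\pi(y_l))$. These last factors sum to at most 1. Hence
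$$\sum_k|\partial_jh_k|\le2|\pi'(y_j)|P_{j-1}.$$
This is at most $\sqrt{h_j}$ in case (a), and at most $2\lambda h_j$ in case (b). Integrate along the segment from $y$ to $y'$, using $\sum_jh_j\le1$ and, in case (a), Cauchy–Schwarz. ∎

### 5.2 Proof of Theorem 2

**The game.** Let $K=T$ and $m=\lceil2\ln(4nT)\rceil$. Each $X_i$ is the unit ball of $\mathbb R^{Tm}$, whose coordinates we split into $T$ blocks of size $m$. Let $v_{k,i}$ be supported on block $k$, with independent uniform entries $\pm1/\sqrt m$. For each $i$, these vectors are orthonormal. Define
$$y_k(x)=\frac1{\sqrt n}\sum_j\langle v_{k,j},x_j\rangle,$$
and let $y^{-i}_k(x)$ be the same sum without the term $j=i$. By Cauchy–Schwarz and Bessel's inequality, the maps $y$ and $y^{-i}$ are 1-Lipschitz in Euclidean norm, and $\|y-y^{-i}\|_2\le1/\sqrt n$.

Let $\pi(z)$ equal $1$ for $z\le1$, equal $((5-z)/4)^2$ on $[1,5]$, and equal $0$ for $z\ge5$. Set
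$$g_i(x)=\sum_kh_k(y^{-i}(x))\,v_{k,i},\qquad u_i(x)=\langle g_i(x),x_i\rangle .$$
The vector $g_i$ does not depend on $x_i$, so $u_i$ is linear in $x_i$ with gradient $g_i$. Lemma 8(a) gives (1) with $G=L=1$.

**Every profile earns little.** Since $h_k(y)>0$ implies $y_k<5$, Lemma 8(a) gives
$$\sum_iu_i(x)\le\sqrt n\sum_kh_k(y)y_k+n\cdot\frac1{\sqrt n}\le6\sqrt n. \tag{5}$$

**A fixed deviation earns more.** The unit vector $x_i^*=T^{-1/2}\sum_kv_{k,i}$ satisfies
$$u_i(x_i^*,x_{-i})=\frac{1-P_T(y^{-i}(x))}{\sqrt T}\ge0. \tag{6}$$

**The algorithm learns one direction per round.** Fix its random seed. Consider a modified run in which the feedback in round $t$ keeps only the terms $k\le t$ of each $g_i$. Extend the algorithm arbitrarily to histories that no game produces.

In this run $x^t$ depends only on the vectors $v_{k,j}$ with $k<t$. Given those vectors, $y_t^{-i}(x^t)$ is a sum of independent signs whose squared coefficients total at most $1/m$. By Hoeffding's inequality, it exceeds 1 with probability at most $e^{-m/2}$.

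So with probability at least $3/4$, we have $y_t^{-i}(x^t)\le1$ for all $i$ and $t$. On this event all omitted terms vanish, the modified run equals the true run, and $P_T(y^{-i}(x^t))=0$ throughout. By (5) and (6),
$$\mathbb E\,\frac1n\sum_i\mathrm{Reg}_i(T)\ge\frac34\sqrt T-\frac{6T}{\sqrt n}\ge\frac{\sqrt T}4 .\qquad∎$$

### 5.3 Proof of Corollary 3

For the first upper bound, use online gradient ascent if $T\le n$, and Theorem 1(a) otherwise. The second upper bound is Theorem 1(a).

If $n\ge144$, apply Theorem 2 at time $\min\{T,\lfloor n/144\rfloor\}$. For general parameters, scale strategies by $D/2$ and utilities by $LD^2/4$. The scaled game has Lipschitz constant $L$ and gradients of norm at most $LD/2\le G$.

Finally, a constant gradient of norm $G$ with a random sign forces expected regret $GD/2$ in round 1. This supplies the $GD$ term and covers $n<144$. ∎

## 6. The lower bound for finite games

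Finite games present an additional difficulty. A fully mixed profile gives positive weight to every payoff entry, so one exact expected payoff can reveal all the hidden directions.

Against a deterministic algorithm, one can adapt the game to the queries, as in [11]. A randomized algorithm requires a single distribution over games. We obtain one by adding a small Gaussian mask whose covariance matches the part of the game that is still hidden.

### 6.1 A masking lemma

Let $I$ be a finite set, and let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_K)$ have independent, finitely valued components. Let $\varphi_k\in\mathbb R^I$ be a function of $\varepsilon_1,\dots,\varepsilon_k$. Assume the following for each $e\in I$.

- We have $\sum_k|\varphi_k(e)|\le1$.
- For each $k$ there is an event $\mathcal E_k(e)$, determined by $\varepsilon_k$ and of probability at most $p$, outside which $\varphi_l(e)=0$ for all $l>k$.

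An *$r$-row procedure* run on $W\in\mathbb R^I$ deterministically and adaptively chooses matrices $A_1,A_2,\dots$ with $r$ rows each. After choosing $A_t$, it receives the answer $A_tW$.

**Lemma 9.** Suppose $\sigma>0$ and $2p\sigma^2K\le1$. There is a random vector $Z\in\mathbb R^I$ with the following properties, where $W=\sum_k\varphi_k+Z$.

(i) Given $\varepsilon$, each $Z(e)$ is a centered Gaussian of variance at most $2p\sigma^2K$.

(ii) For every $r$-row procedure there is a random vector $W'$ such that
$$d_{\rm TV}\big((\varepsilon,W),(\varepsilon,W')\big)\le\frac{K\sqrt r}{2\sigma},$$
and the first $K-1$ answers on $W'$ are jointly independent of $\varepsilon_K$.

*Proof.* Let $\xi_1,\dots,\xi_K$ be independent standard Gaussian vectors in $\mathbb R^I$, independent of $\varepsilon$. Set $R_K=0$. For $k=K,\dots,1$, define

$$
C_k=\mathbb E[R_kR_k^{\top}\mid\varepsilon_1,\dots,\varepsilon_{k-1}],\qquad S_k=C_k^{1/2},\qquad R_{k-1}=\varphi_k+\sigma S_k\xi_k+R_k .
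$$

Put $Z=\sigma\sum_kS_k\xi_k$, so that $W=R_0$. Note that $R_k$ depends only on $\varepsilon$ and $\xi_{k+1},\dots,\xi_K$.

**Part (i).** We first show by backward induction that $R_k(e)=0$ outside $\bigcap_{j\le k}\mathcal E_j(e)$. Suppose this holds for $k$, and that $\mathcal E_j(e)$ fails for some $j<k$. Then $\varphi_k(e)=R_k(e)=0$. This failure is determined by $\varepsilon_1,\dots,\varepsilon_{k-1}$, so $C_k(e,e)=0$. Row $e$ of $S_k$ therefore vanishes, and $R_{k-1}(e)=0$.

Next, $C_k(e,e)\le2p$, again by backward induction. If this holds for all larger indices, then
$$\mathbb E[R_k(e)^2\mid\varepsilon]\le1+\sigma^2\sum_{l>k}C_l(e,e)\le2 .$$
Moreover, $R_k(e)$ vanishes outside $\mathcal E_k(e)$, an event of conditional probability at most $p$ given $\varepsilon_1,\dots,\varepsilon_{k-1}$. This gives $C_k(e,e)\le2p$, and (i) follows.

**Part (ii).** Let $\mathcal F_k$ be generated by $\varepsilon_1,\dots,\varepsilon_k$ and $\xi_1,\dots,\xi_k$. Put $\omega_k=S_k^+R_k$, where $+$ denotes the pseudoinverse. Since $\mathbb E[R_kR_k^\top\mid\mathcal F_{k-1}]=C_k$, we have almost surely
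$$R_k=S_k\omega_k,\qquad\mathbb E[\omega_k\omega_k^\top\mid\mathcal F_{k-1}]\preceq\mathrm{Id}. \tag{7}$$

We construct vectors $W^{(k)}=F_k+M_kR_k$ with three properties:

- The vector $F_k$ and the matrix $M_k$ are $\mathcal F_k$-measurable.
- The first $k$ answers of the procedure on $W^{(k)}$ are $\mathcal F_k$-measurable.
- Its queries in that run satisfy $A_tM_k=0$ for $t\le k$.

Start with $F_0=0$ and $M_0=\mathrm{Id}$, so that $W^{(0)}=W$.

Suppose $W^{(k-1)}$ has been constructed. The query $A_k$ in its run is $\mathcal F_{k-1}$-measurable. Let $\Pi$ be the orthogonal projection onto the row space of $A_kM_{k-1}S_k$. It is $\mathcal F_{k-1}$-measurable and has rank at most $r$. Define

$$F_k=F_{k-1}+M_{k-1}(\varphi_k+\sigma S_k\xi_k),\qquad M_k=M_{k-1}S_k(\mathrm{Id}-\Pi)S_k^+ .$$

Then

$$
\begin{aligned}
W^{(k-1)}&=F_{k-1}+M_{k-1}\varphi_k+M_{k-1}S_k(\sigma\xi_k+\omega_k),\\
W^{(k)}&=F_{k-1}+M_{k-1}\varphi_k+M_{k-1}S_k(\sigma\xi_k-\Pi\omega_k+\omega_k).
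\end{aligned} \tag{8}
$$

The difference lies in the range of $M_{k-1}$. So the first $k-1$ answers are unchanged, and hence so are the first $k$ queries. We have $A_tM_k=0$ for $t<k$ by induction, and for $t=k$ by the choice of $\Pi$. The $k$-th answer is thus $A_kF_k$, which is $\mathcal F_k$-measurable. All three properties hold.

Now condition on $\varepsilon$ and on all $\xi_l$ with $l\ne k$. Everything in (8) except $\xi_k$ is then fixed. The two lines are the same affine function of $\xi_k$ and of $\xi_k-\Pi\omega_k/\sigma$, respectively. Pinsker's inequality gives $d_{\rm TV}(N(0,\mathrm{Id}),N(\mu,\mathrm{Id}))\le\|\mu\|_2/2$. Together with (7), this yields

$$d_{\rm TV}\big((\varepsilon,W^{(k-1)}),(\varepsilon,W^{(k)})\big)\le\frac{\mathbb E\|\Pi\omega_k\|_2}{2\sigma}\le\frac{\sqrt r}{2\sigma}.$$

Take $W'=W^{(K-1)}$ and use the triangle inequality. Its first $K-1$ answers are $\mathcal F_{K-1}$-measurable, hence independent of $\varepsilon_K$. ∎

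### 6.2 Proof of Theorem 4

**Parameters.** Put

$$r=nb,\quad\ell=\lceil T/b\rceil,\quad K=b\ell,\quad\lambda=\sqrt{18\ln r/n},\quad p=e^{-\lambda^2n/2}=r^{-9},\quad\sigma=r^2 .$$

The hypotheses give $r>10^5$ and $T\le K\le2T\le r$. In particular, $2p\sigma^2K\le2r^{-4}\le1$.

Let $U$ be a sum of $\ell$ independent uniform signs, and put $\beta=\mathbb E|U|/\ell$. Hölder's inequality, with $\mathbb EU^2=\ell$ and $\mathbb EU^4\le3\ell^2$, gives $\beta\ge1/\sqrt{3\ell}$. Using the upper bound on $T$, we obtain

$$\beta\ge\sqrt{\frac b{6T}},\qquad\frac1n\le\lambda\le\frac\beta{40}. \tag{9}$$

**The game.** Each player has action set $\{\pm1\}^b$. Any remaining actions are duplicates, which affect neither the available information nor the regret.

Let $I$ be the set of triples $(i,j,s_{-i})$, where $i\in[n]$, $j\in[b]$, and $s_{-i}$ is a pure profile of the opponents of $i$. Then $|I|\le r2^r$. A table $W\in\mathbb R^I$ defines payoffs

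$$u_i(s)=\frac12+\frac14\sum_{j=1}^bs_{i,j}\,W(i,j,s_{-i}). \tag{10}$$

All feedback at a mixed profile $x$ is determined by the $r$ numbers $\mathbb E_{s_{-i}\sim x_{-i}}W(i,j,s_{-i})$. So an algorithm with a fixed seed is an $r$-row procedure. As before, we extend it arbitrarily to histories that no valid game produces.

Let $\varepsilon_k=(\varepsilon_{k,i})_{i\in[n]}$, for $k\in[K]$, consist of independent uniform signs. Fix a map $j:[K]\to[b]$ taking each value $\ell$ times. Put
$$v_{k,i}(a)=\varepsilon_{k,i}\,a_{j(k)},\qquad Y_k(s)=\sum_iv_{k,i}(s_i),$$
and let $Y_k^{-i}$ omit the $i$-th term. Use the stopping rule with $\pi(z)=\min\{1,e^{-\lambda(z-\lambda n)}\}$, and define

$$\varphi_k(i,j,s_{-i})=\mathbf 1\{j=j(k)\}\ \varepsilon_{k,i}\ h_k(Y^{-i}(s)).$$

The hypotheses of Lemma 9 hold with $\mathcal E_k(i,j,s_{-i})=\{Y_k^{-i}(s)>\lambda n\}$, which has probability at most $p$ by Hoeffding's inequality. Let $W=\sum_k\varphi_k+Z$ be the resulting table.

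**A good event.** Let $s^*_{i,j}$ be the sign of $\sum_{k:j(k)=j}\varepsilon_{k,i}$, with ties resolved as $+1$. By symmetry, $\mathbb E\,v_{k,i}(s_i^*)=\beta$. For fixed $k$, these variables are independent across $i$. Let $\mathcal G$ be the event that

$$Y_k(s^*)\ge(\beta-\lambda)n\ \text{ for all }k,\qquad\text{and}\qquad\|Z\|_\infty\le1/r .$$

Hoeffding's inequality and Lemma 9(i) give
$$\Pr(\mathcal G^c)\le Kp+2r2^re^{-r^2/4}\le\tfrac12 .$$

In the sum in (10), the terms $\varphi_k$ together contribute at most 1 in absolute value. On $\mathcal G$, the mask contributes at most $b/r=1/n$. All payoffs then lie in $[0,1]$. Our distribution over games is the law of (10) conditioned on $\mathcal G$. It does not depend on the algorithm.

**The gain from deviating to $s^*$.** Fix a pure profile $s$ and write $Y=Y(s)$. If $Y_k>2\lambda n$, then $h_k(Y)\le e^{-\lambda^2n}=p^2$. Since $Y_k\le n$,
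$$\sum_kh_k(Y)Y_k\le2\lambda n+Knp^2\le3\lambda n .$$
Also $\|Y-Y^{-i}\|_\infty\le1$, so Lemma 8(b) gives $\|h(Y)-h(Y^{-i})\|_1\le2\lambda$. On $\mathcal G$, therefore,

$$
\begin{aligned}
4\sum_i\big[u_i(s_i^*,s_{-i})-u_i(s)\big]
&\ge\sum_{i,k}h_k(Y^{-i})\big(v_{k,i}(s_i^*)-v_{k,i}(s_i)\big)-2\lambda n\\
&\ge\sum_kh_k(Y)\big(Y_k(s^*)-Y_k\big)-6\lambda n\\
&\ge n\big[\beta\,(1-P_K(Y))-10\lambda\big].
\end{aligned} \tag{11}
$$

**The algorithm rarely passes the last stage.** We have $P_K(Y(s))\le\mathbf 1\{Y_K(s)>\lambda n\}$. For $t\le T$, put
$$q_t=\Pr_{s\sim x^t}[Y_K(s)>\lambda n].$$

The profile $x^t$ is determined by the first $t-1\le K-1$ answers. In the run on the table $W'$ of Lemma 9(ii), it is independent of $\varepsilon_K$, so in that run $\mathbb Eq_t\le p$. Since $q_t$ is a $[0,1]$-valued function of $\varepsilon$ and the table, the true run satisfies
$$\mathbb Eq_t\le p+\frac{K\sqrt r}{2\sigma}\le r^{-9}+\frac1{2\sqrt r}\le\frac18 .$$
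Hence $\mathbb E[q_t\mid\mathcal G]\le1/4$.

Average (11) over $s\sim x^t$, sum over $t$, and use (9):

$$
\mathbb E\Big[\frac1n\sum_i\mathrm{Reg}_i(T)\ \Big|\ \mathcal G\Big]
\ge\frac T4\Big(\frac{3\beta}4-10\lambda\Big)
\ge\frac{\beta T}8\ge\frac{\sqrt{bT}}{20}.
$$

This holds for every seed, and therefore for every randomized algorithm. ∎
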